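\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{probl}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{quest}[equation]{Question}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\del}{\partial}
\newcommand{\tx}{\tilde x}
\newcommand{\nb}{\langle b\rangle}
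\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\title{The second main theorem for degenerating families\\ of semi-abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Corvaja, Noguchi and Zannier began a Nevanlinna theory for holomorphic sections of semi-abelian schemes, assuming good reduction at the singularities of the section. We remove this assumption and lower the truncation level to one. Our Second Main Theorem holds for every family of varieties of maximal quasi-Albanese dimension, over a base of any dimension. Its exceptional set and its constant depend neither on the holomorphic curve nor on its domain. For sections it is the inequality conjectured by Griffiths, and we settle the problems of those authors on Zariski-closures and omitted divisors. For algebraic curves we obtain a height inequality of Vojta's type, linear in the genus, with no isotriviality hypothesis.
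\end{abstract}

\section{Introduction}\label{intr}
Let $A$ be a complex semi-abelian variety. Two theorems govern the entire curves in $A$. The logarithmic Bloch--Ochiai Theorem says that their Zariski-closures are cosets (cf.\ \cite{nw}). The Second Main Theorem of Noguchi--Winkelmann--Yamanoi \cite{nwy1,nwy2} and Yamanoi \cite{y04} says that a Zariski-dense entire curve meets a reduced divisor as often as its growth permits, even if multiplicities are ignored.

Corvaja, Noguchi and Zannier \cite{cnz} replaced $A$ by a semi-abelian scheme $\sA\to B$ over an affine curve or a punctured disk, and entire curves by holomorphic sections. For families which stay smooth over the punctures they gave a Second Main Theorem, truncated at some level $k$, and theorems of big Picard and Bloch--Ochiai type. Among the semi-abelian schemes with bad reduction they treated the Legendre scheme and its base changes. Their paper leaves the following problems open for a general $\sA\to B$.

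\begin{probl}\label{p1}
Prove a Second Main Theorem which allows $\sA$ to degenerate at the punctures.
\end{probl}
\begin{probl}\label{p2}
Describe the Zariski-closure of a holomorphic section.
\end{probl}
\begin{probl}\label{p3}
Decide whether a section omitting a relatively big divisor $\sD$ is rational, and whether a non-degenerate section meets $\sD$ in a Zariski-dense subset of $\sD$.
\end{probl}

We shall solve them in a wider setting. A \emph{covering} is a connected Riemann surface $Y$ with a proper surjective holomorphic map $\xi$ onto $\C$ (the global case) or onto $\{|z|>1/2\}$ (the local case). We put $\ell(r)=1$ in the first case and $\ell(r)=\log r$ in the second. Order functions and counting functions on $Y$ are divided by $\deg\xi$, and $N_\xi(r)$ is the counting function of the ramification divisor of $\xi$. The symbol $\|$ means that an estimate holds for $r$ outside a set of finite Lebesgue measure.

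Let $X$ be a smooth complex projective variety and let $\pi:X\to S$ be a morphism onto a projective variety, with geometrically irreducible generic fiber $X_K$, where $K=\C(S)$. Let $\del X\subsetneq X$ be Zariski-closed, with complement $X^\circ$. For a holomorphic map $f:Y\to X$ whose image is not in $\del X$ we set
\begin{equation}\label{err}
\cE_f(r)=T_{\pi\circ f}(r)+N_1(r,f^*\del X)+N_\xi(r)+\log^+T_f(r)+\log r .
\end{equation}
Here $T_f$ and $T_{\pi\circ f}$ refer to fixed ample line bundles $L$ on $X$ and $L_S$ on $S$.

\begin{thm}[Main Theorem]\label{main}
Assume that there is a $K$-morphism $a:X^\circ_K\to A$ to a semi-abelian variety over $K$ which is generically finite onto its image. Let $D$ be a simple normal crossing divisor on $X$ and let $\epsilon>0$. Then there are a Zariski-closed $\Sigma\subsetneq X$ and a constant $C$ such that
\[
T_f(r;K_X+D)\le N_1(r,f^*D)+\epsilon T_f(r)+C\,\cE_f(r)+O(\ell(r))\ \|
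\]
for every covering $Y$ and every holomorphic map $f:Y\to X$ with $f(Y)\not\subset\Sigma$. Only the $O$-constant and the exceptional radii depend on $Y$ and $f$.
\end{thm}

For a transcendental section of $X^\circ$ over a curve one has $\cE_f(r)=o(T_f(r))$, and the theorem is Griffiths' conjecture with truncation level one. Arbitrary divisors and subschemes of a semi-abelian scheme are treated in Theorem \ref{smt}. The three problems are answered in \S\ref{sections}, and the algebraic case is in \S\ref{heights}.

When $S$ is a point and $A$ is abelian, Theorem \ref{main} is essentially due to Yamanoi \cite{y15}. For a constant semi-abelian variety the closest results are \cite{nwy2} and the big Picard theorem of Cadorel--Deng--Yamanoi \cite{cdy}. Moving divisors in a torus were treated by Guo--Sun--Wang \cite{gsw}, and over function fields in \cite{gnsw}. For non-isotrivial abelian varieties, the recent progress concerns rational sections. Xie--Yuan and Gao proved the geometric Bombieri--Lang conjecture for their finite covers (see \cite{xie}). Gao \cite{gao}, going beyond Buium \cite{bu}, proved the gcd and $abc$ inequalities for the points of an abelian variety over a fixed function field. Theorem \ref{alg} extends these two inequalities to algebraic points of all degrees, to semi-abelian varieties and to arbitrary bases. We do not use these results.

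The proof does not follow \cite{cnz}. The jet coordinates of \S4.1 there come from linear coordinates $x_j$ on $\Lie(\sA)$, and the forms $dx_j$ descend to $\sA$ only if the periods are constant. We pass instead to a vector extension and its logarithmic derivative, an idea of Manin and Buium (cf.\ \cite{bu,bp}). The degenerations are controlled by estimates for the Hodge norm of flat sections (\S\ref{flat}), which lead to the key Propositions \ref{inv} and \ref{torsor}. Level one is reached by the auxiliary-section method of \cite{y04,nwy2}, carried out on the vector extension. Uniformity comes from an ultraproduct, in the spirit of globally valued fields \cite{gvf}.

\section{Small functions}\label{small}
\subsection{Places}
Let $Y$ be a covering of degree $d$. Put $Y(r)=\{|\xi|<r\}$ in the global case and $Y(r)=\{1<|\xi|<r\}$ in the local case. For a measure $\eta$ on $Y$ we set
\[
T(r;\eta)=\frac1d\int_1^r\frac{ds}s\int_{Y(s)}\eta .
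\]
For each $r>1$ we have a measure space $\Omega$ of \emph{places}. The finite places are the points $y\in Y(r)$, with mass $d^{-1}\log(r/\max\{1,|\xi(y)|\})$; for a meromorphic function $h$ we put $|h|_y=e^{-\ord_yh}$. The infinite places are the points of $\{|\xi|=r\}$, with the probability measure induced by $\arg\xi$, and there $|h|_y=|h(y)|$. Thus $T_h(r)=\int_\Omega\log^+|h|$ is Nevanlinna's characteristic, and Jensen's formula reads $\int_\Omega\log|h|=O(\ell(r))$ for $h\neq0$.

Write $h'=dh/d\xi$. The lemma on the logarithmic derivative (cf.\ \cite{n85}) holds with an \emph{absolute} constant $c_0$:
\begin{equation}\label{ldl}
m(r,h'/h)\le c_0(\log^+T_h(r)+\log r)+O(\ell(r))\ \| .
\end{equation}
The usual proof gives this. Indeed, let $\Psi$ be the probability measure on $\P^1$ with density proportional to $|w|^{-2}(1+\log^2|w|)^{-1}$. The First Main Theorem gives $T(r;h^*\Psi)\le T_h(r)+O(\ell(r))$. By Borel's lemma, applied twice, the mean of $|h'/h|^2(1+\log^2|h|)^{-1}$ on $\{|\xi|=r\}$ is $O(r(T_h(r)+\ell(r))^4)\,\|$. The concavity of the logarithm then yields \eqref{ldl}.

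\subsection{The fields $M$ and $F$}\label{fields}
Let $(Y_i)_{i\in I}$ be a family of coverings, let $\cE_i(r)\ge0$ be functions, and fix an ultrafilter on $I$. A quantity $q=(q_i(r))$ is \emph{small} if there is a constant $C$ such that, for almost all $i$,
\[
|q_i(r)|\le C\,\cE_i(r)+O(\ell(r))\ \| .
\]
The $O$-constant and the exceptional radii may depend on $i$; constants called $C$ or $k$ never do. We always assume that $N_\xi(r)+\log r$ is small. We write $q\lesssim q'$ if $q-q'$ is bounded above by a small quantity, and we drop the index $i$. A function on $\Omega$, given for all $i$ and $r$, is small if the integral of its absolute value is small. A set of places is small if its measure is small; an example is the set of infinite places.

In the ultraproduct of the fields of meromorphic functions on the $Y_i$ we consider the subfields
\[
M=\{h:\ \log^+T_h\text{ is small}\}\ \supset\ F=\{h:\ T_h\text{ is small}\}.
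\]
Finitely many equations and inequations over $M$ hold on $Y_i$ for almost all $i$. (If $I$ is a point, $F$ is an ordinary field of small functions.) Let $h\in M^*$ and let $\mathbf 1_h$ be the characteristic function of its set of zeros and poles. By \eqref{ldl} at the infinite places, and by comparing orders at the finite ones,
\begin{equation}\label{der}
\log^+|h'/h|\le\mathbf 1_h+\text{small},\qquad \log^+|h'|\le2\log^+|h|+\text{small}.
\end{equation}
So $M$ and $F$ are differential fields. The field $F$ contains the constants of $M$. It is algebraically closed in $M$, since the roots of a monic polynomial are bounded in terms of its coefficients. For a set of places $\Omega'$, let $M(\Omega')$ be the set of $h\in M$ such that $\log^+|h|$ is small on $\Omega'$. By \eqref{der} it is a differential $F$-algebra, and $M(\Omega)=F$.

We may adjoin to $F$ a root of an irreducible monic polynomial. This replaces $Y$ by a finite cover, ramified only over the poles of the coefficients and the zeros of the discriminant. Hence $N_\xi$ stays small, and the integrals of functions coming from $Y$ do not change. We call this a \emph{finite extension}, and keep the letters $M$ and $F$.

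\subsection{Bounded points and integral points}\label{points}
Let $Q$ be a variety over $F$. A point $p\in Q(M)$ is \emph{bounded} if there are a finite affine open covering $\{Q_\beta\}$ and a partition $\Omega=\bigsqcup\Omega_\beta$ such that the regular functions on $Q_\beta$ take values in $M(\Omega_\beta)$ at $p$. (We take $\Omega_\beta=\emptyset$ if $p\notin Q_\beta$.) For a closed subscheme $Z\not\ni p$ with equations $g_j$ on $Q_\beta$ we put
\[
\lambda_Z(p)=\log^+\frac1{\max_j|g_j(p)|}\quad\text{on }\Omega_\beta .
\]
The standard formalism of Weil functions and heights applies, with small functions as error terms (cf.\ \cite{la} Chap.~10). Any finite affine covering may be used. Points of projective varieties are bounded. Up to small functions, $\lambda_Z$ is independent of the choices, compatible with pull-backs and additive in divisors. On a projective variety there are order functions $T_p(L)$, additive and functorial in $L$, and for ample $L$ the point $p$ is $F$-rational if and only if $T_p(L)$ is small. Finally, let $\varphi$ be a morphism from $Q$ to a projective variety and let $Z$ be the divisor of a section of $\varphi^*L$. Then Jensen's formula gives the First Main Theorem
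\begin{equation}\label{fmt}
\int_\Omega\lambda_Z(p)=T_{\varphi(p)}(L)+\text{small}.
\end{equation}

Finitely many varieties and morphisms over $F$ have \emph{models} over a finitely generated ring $\C[b]=\C[b_1,\dots,b_s]\subset F$. The poles of the $b_j$ form a small set. We call $p\in Q(M)$ \emph{integral} if it is an $\O_{Y,y}$-point of the model of $Q$ for all $y$ outside a small set. Bounded points are integral, and morphisms preserve integrality. For integral $p\notin Z$, the intersection multiplicity of $p$ with the model of $Z$ is defined outside a small set. It gives truncated counting functions $N_k(p,Z)$, well defined up to small quantities. If $p$ is bounded, then $N_k(p,Z)=\int_\Omega\min\{k,\lambda_Z(p)\}+\text{small}$.

\subsection{Generic families}\label{generic}
Suppose that Theorem \ref{main} fails for some $\epsilon$. Let $I$ be the directed set of pairs $i=(\Sigma,C)$ with $\Sigma\supset D\cup\del X$, and let $f_i$ be a counterexample for the pair $i$. Take $\cE_i=\cE_{f_i}$ and an ultrafilter containing all the sets $\{i\ge i_0\}$. Then $x=(f_i)$ is a point of $X(M)$ lying over the generic point of $X$. By \eqref{err} we have $K\subset F$, and $x$ is an integral point of $X^\circ_K\otimes F$. To reach a contradiction it suffices to prove
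\begin{equation}\label{goal}
T_x(K_X+D)\lesssim N_1(x,D)+\epsilon T_x(L).
\end{equation}

\section{Growth of flat sections}\label{flat}
Let $A_0$ be a polarized abelian variety over $F$, let $\tilde A_0$ be its universal vector extension, and let $\cH=\Lie(\tilde A_0)$, with the Gauss--Manin connection $\nabla$. We take a model over a smooth $S_0=\mathrm{Spec}\,\C[b]\subset\C^s$ on which $\cH$ has a frame and $A_0$ has a nowhere vanishing invariant volume form $\eta$. We pull it back by $b:Y^*\to S_0$. Here and below $Y^*$ is the complement in $Y$ of a closed discrete set, which we enlarge when needed. Put $\nb=2+\max_j|b_j|$, a function on $Y^*$.

Let $\|\cdot\|$ be the Hodge norm, on $\cH$ or on a bundle $E$ built from $\cH$ by duals, direct sums, and symmetric and exterior powers. We use three facts.

(a) The Hodge norm has moderate growth with respect to the algebraic structure (\cite{de}, \cite{cks}). That is, it differs from the Euclidean norm $|\cdot|$ of an algebraic frame by a factor between $\nb^{-C}$ and $\nb^C$. Likewise $\nb^{-C}\le\|\eta\|\le\nb^C$.

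(b) The form $\omega=-dd^c\log\|\eta\|^2\ge0$ is the pull-back, by the period map, of an invariant K\"ahler form on the Siegel space.

(c) If $\sigma\ne0$ is a flat local section of $E$ and $\varphi=\log\|\sigma\|^2$, then
\[
d\varphi\wedge d^c\varphi\le C\omega,\qquad dd^c\varphi\le C\omega .
\]
To see (c), regard $\varphi$ as a function on the Siegel space. By the action of the real symplectic group it suffices to bound its first two derivatives at one point. They depend continuously on the line $\C\sigma$, which varies in a compact projective space.

\begin{lem}\label{subh}
Let $\varphi$ be smooth and subharmonic on $Y^*$, with $\varphi\le C\log\nb$. Then the form $dd^c\varphi$ has locally finite mass on $Y$, and $T(r;dd^c\varphi)$ is small. In particular this holds for $\omega$.
\end{lem}
\begin{proof}
Let $z$ be a coordinate at a point of $Y\setminus Y^*$ where $b$ has a pole of order $m\ge0$. Then $\varphi+Cm\log|z|$ is bounded above, so it extends as a subharmonic function. Hence the current $dd^c[\varphi]$ on $Y$ is at least the form $dd^c\varphi$ minus a constant multiple of the polar divisor of $b$. Jensen's formula bounds $T(r;dd^c\varphi)$ by $C'\sum_jT_{b_j}(r)+O(\ell(r))$.
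\end{proof}

\begin{lem}\label{stable}
Every $\nabla$-stable subspace of $E\otimes_FM$ is defined over $F$.
\end{lem}
\begin{proof}
Taking an exterior power, we may assume that the subspace is a line. In an algebraic frame it is a holomorphic map $\gamma:Y\to\P^N$. Locally on $Y^*$ it is spanned by a flat section $\sigma$. The function
\[
\varphi=\log\frac{|\sigma|^2}{\|\sigma\|^2}-C\log\|\eta\|^2
\]
is well defined on $Y^*$, and $dd^c\varphi\ge\gamma^*\omega_{\mathrm{FS}}$ by (b) and (c). By (a) and Lemma \ref{subh}, the order function of $\gamma$ is small.
\end{proof}

The next lemma is a length-area estimate.

\begin{lem}\label{length}
Let $\psi\ge0$ be locally Lipschitz on $Y^*$, with $d\psi\wedge d^c\psi\le C\omega$ almost everywhere. Then the mean of $\psi$ on $\{|\xi|=r\}$ is small. The mean of $\psi$ on a circle of radius $\rho$ about any point of $Y$ is $o(\log(1/\rho))$ as $\rho\to0$.
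\end{lem}
\begin{proof}
Let $\mu(s)$ be the mean on $\{|\xi|=e^s\}$ and let $\kappa(s)=d^{-1}\int_{Y(e^s)}\omega$. Fix $s_0>0$ with $\{|\xi|=e^{s_0}\}\subset Y^*$. Integration along the lifts of almost all rays and the Cauchy--Schwarz inequality give
\[
\mu(s)\le\mu(s_0)+C'\int_{s_0}^s\sqrt{\kappa'(t)}\,dt .
\]
We use $\sqrt{\kappa'}\le w\kappa'+1/w$ with $w(t)=s-t+(1+\kappa(s))^{-1}$. For $r=e^s$ the integral is then at most
\[
T(r;\omega)+1+\log\bigl(1+s(1+\kappa(s))\bigr).
\]
By Borel's lemma $\kappa(s)\le r(1+T(r;\omega))^2\,\|$. So the first assertion follows from Lemma \ref{subh}. Since $\omega$ has finite mass near any point of $Y$, radial integration and the Cauchy--Schwarz inequality bound the second mean by $O(\sqrt{\log(1/\rho)})$.
\end{proof}

\section{Logarithmic derivatives of integral points}\label{logder}
Let $0\to\bT\to A\to A_0\to0$ be a semi-abelian variety over $F$ with $\bT=\bG_m^l$. Let $x\in A(M)$ be an integral point, with image $x_0\in A_0(M)$.

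\subsection{Lifting to a vector extension}
We recall some facts from \cite{bp}, \S\S2--3 and Appendix. The group $\tilde A=A\times_{A_0}\tilde A_0$ has a unique $D$-group structure, that is, a derivation of its structure sheaf which extends that of $F$ and respects the group law. This defines a connection $\nabla$ on $\Lie(\tilde A)$ and a logarithmic derivative $\ld:\tilde A(M)\to\Lie(\tilde A)\otimes M$, which is a homomorphism. For holomorphic local sections one has $\ld\circ\exp=\nabla$. On $\bT$ one has $\ld u=u'/u$. The structure passes to the quotients by $\bT$ and by $\nabla$-stable vector subgroups, and on $\cH$ it induces the Gauss--Manin connection.

Let $G$ be the quotient of $\tilde A$ by the largest $\nabla$-stable subspace of $\ker(\tilde A\to A)$. Put $G_0=G/\bT$ and $\mathfrak g=\Lie(G)$. The vector group $V=\ker(G\to A)\subset\mathfrak g$ has no non-zero $\nabla$-stable subspace.

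\begin{lem}\label{lift}
The point $x$ has a lift $\tx\in G(M)$ such that $\alpha=\ld\tx$ is $F$-rational and the image $\tx_0\in G_0(M)$ is bounded.
\end{lem}
\begin{proof}
Put $V_{-1}=\mathfrak g$, $V_0=V$ and $V_{j+1}=\{v\in V_j:\nabla v\in V_j\}$ for $j\ge0$. These subspaces decrease to $0$, and $\nabla$ induces injective $F$-linear maps $V_j/V_{j+1}\to V_{j-1}/V_j$. Lift a complement of each image to $V_{j-1}$, and let $\mathfrak c\subset\mathfrak g$ be the sum of the lifts. Descending along the filtration, we can write every $w\in\mathfrak g\otimes M$ uniquely as $\nabla v+c$ with $v\in V\otimes M$ and $c\in\mathfrak c\otimes M$. Moreover $v=\Lambda w$ for a linear differential operator $\Lambda$ with coefficients in $F$. Hence $x$ has a unique lift $\tx$ with $\ld\tx\in\mathfrak c\otimes M$.

Cover $A_0$ by affine open sets $U_\beta$ over which $G\to A_0$ has sections $s_\beta$, and take a partition $\{\Omega_\beta\}$ for the bounded point $x_0$. Write $\tx=s_\beta(x_0)+u+v$ with $u\in\bT(M)$ and $v\in V\otimes M$. As $x$ is integral, the zeros and poles in $\Omega_\beta$ of the coordinates of $u$ form a small set. By \eqref{der}, $u'/u$ has entries in $M(\Omega_\beta)$. So has $\ld s_\beta(x_0)$, whose entries are polynomials over $F$ in the coordinates of $x_0$ and their derivatives. Let $w$ be the sum of these two vectors. Then $v=-\Lambda w$ and $\alpha=w+\nabla v$ have entries in $M(\Omega_\beta)$. This holds for every $\beta$, which proves both assertions.
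\end{proof}

Let $\delta$ be the sum of the $D$-group derivation of $\O_G$ and the invariant vector field $\alpha$. It is defined over $F$, it descends to $G_0$, and by the definition of $\ld$ we have
\begin{equation}\label{delta}
h(\tx)'=(\delta h)(\tx)\qquad(h\in\O_{G,\tx}).
\end{equation}
We call a closed subscheme \emph{invariant} if its ideal is stable under $\delta$.

For a character $\chi$ of $\bT$, let $u^\chi$ be the corresponding monomial in the toric coordinates over $U_\beta$. The derivation $\delta$ commutes with translations by $\bT(\C)$. So $\delta u^\chi/u^\chi$ is a regular function on $G_0|_{U_\beta}$. Evaluating at $\tx$, we see that $M_0=F(\tx_0)$ is a differential field containing every $(u^\chi)'/u^\chi$. Put $\Xi=\{\chi:u^\chi\in M_0\}$; it does not depend on the chart. The following argument is classical.

\begin{lem}\label{monom}
Monomials $u^\chi$ with exponents distinct modulo $\Xi$ are linearly independent over $M_0$.
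\end{lem}
\begin{proof}
Differentiate a shortest relation. By minimality, all its terms have the same logarithmic derivative. Their ratios are therefore constants, which lie in $F$. This is a contradiction.
\end{proof}

\subsection{Invariant subschemes}

\begin{prop}\label{inv}
If $W\subset G_0$ is invariant and $\tx_0\notin W$, then $\lambda_W(\tx_0)$ is small.
\end{prop}
\begin{proof}
We take models over $S_0$ as in \S\ref{flat}, with $W$ flat over $S_0$, and enlarge $\C[b]$ so that it contains all the coefficients used below. For $y\in Y^*$ let $\exp:\cH_y\to G_{0,y}$ be the exponential map of $\tilde A_0$ followed by the projection.

\emph{Step 1: the distance in the Lie algebra.} Put
\[
\mathsf W_y=\{\sigma\in\cH_y:\ \tx_0(y)+\exp\sigma\in W_y\},\qquad
\psi(y)=\sup_{\sigma\in\mathsf W_y}\log^+\frac1{\|\sigma\|},
\]
with $\psi=0$ if the set is empty. If $\sigma$ is a flat local section, then $\tx_0+\exp\sigma$ has the same logarithmic derivative as $\tx_0$, so it satisfies \eqref{delta}. Along it, the equations of $W$ satisfy a homogeneous linear differential system with holomorphic coefficients. Hence it either lies in $W$ or avoids $W$. Thus the closed sets $\mathsf W_y$ are preserved by parallel transport, and they do not contain $0$. By (c), $\psi$ satisfies the hypotheses of Lemma \ref{length}.

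\emph{Step 2: the distance in the group.} Embed an affine neighborhood $U$ of $0\in G_0$ as a closed subvariety of affine space, with coordinates $z=(z_1,\dots,z_N)$ vanishing at $0$. For a complex point $p$ of the model of $G_0$ put
\[
\phi(p)=\min\bigl\{1,\ \inf\{|z(w)|:\ w\in U,\ p+w\in W\}\bigr\},
\]
where $w$ lies in the same fiber as $p$. We claim that
\begin{equation}\label{dist}
\phi(\tx_0(y))\ge\nb^{-C}e^{-\psi(y)}\qquad(y\in Y^*).
\end{equation}
Let $n=\dim G_0$. After a linear change of coordinates, $U$ satisfies equations $z_j=Q_j(z)$ for $j>n$, where the polynomials $Q_j$ have no terms of degree less than $2$. By the contraction principle, in a polydisk of radius $\nb^{-C'}$ these equations define a graph over $(z_1,\dots,z_n)$ with Lipschitz constant at most $1$. There $U_y$ coincides with the graph, being closed and of dimension $n$ at $0$. So a point $w\in U_y$ in the polydisk is joined to $0$ by a path of length at most $C'|z(w)|$. We integrate the invariant $1$-forms along this path and lift the result to $\cH_y$ by a fixed linear splitting. By (a) we obtain $w=\exp\sigma$ with $\|\sigma\|\le\nb^{C''}|z(w)|$. This proves \eqref{dist}.

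\emph{Step 3: comparison with the equations of $W$.} Let $G_\beta$ be an affine chart of the model of $G_0$, closed in an affine space with coordinates $(b,\zeta)$. Let $g_j$ be equations of $W$ on it. The function $\phi$ is semi-algebraic on $G_\beta(\C)$. It is also continuous. Indeed, the set $\{(p,z(w)):p+w\in W\}$ is closed in $G_\beta\times\C^N$, and its projection to $G_\beta$ is flat, hence open. Moreover $\phi$ vanishes on $W$. The {\L}ojasiewicz inequality, with the polynomial growth of continuous semi-algebraic functions on closed sets (\cite{bcr} \S2.6), gives
\[
\phi^C\le(\nb+|\zeta|)^C\max_j|g_j| .
\]
Together with \eqref{dist}, this shows that on $Y^*$
\[
\log^+\frac1{\max_j|g_j(\tx_0)|}\le C\psi+C\log\bigl(\nb+|\zeta(\tx_0)|\bigr).
\]
This bounds $\lambda_W$ at the infinite places of $\Omega_\beta$. At a finite place $y$ we average over a circle of radius $\rho$, divide by $\log(1/\rho)$ and let $\rho\to0$. By Lemma \ref{length} we get $\lambda_W\le C\log^+\max\{|b|_y,|\zeta(\tx_0)|_y\}$. The entries of $b$ and $\zeta(\tx_0)$ lie in $M(\Omega_\beta)$, and the mean of $\psi$ is small. Hence $\lambda_W$ is small on each $\Omega_\beta$.
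\end{proof}

\subsection{The Zariski-closure over $F$}
Let $P_0\subset G_0$ be the Zariski-closure of $\tx_0$ over $F$. It is invariant by \eqref{delta}. It is geometrically integral, since $F$ is algebraically closed in $M$. The use of jets as differential modules in the next proof is taken from Pillay--Ziegler \cite{pz}.

\begin{prop}\label{torsor}
$P_0$ is a torsor under a connected algebraic subgroup of $G_0$.
\end{prop}
\begin{proof}
The variety $W=(P_0\otimes M)-\tx_0$ contains $0$, and its ideal is stable under the $D$-group derivation. Let $J\subset\mathfrak m$ be the ideals of $W$ and of $0$ in an affine neighborhood of $0$ defined over $F$. The formal exponential identifies the differential module $\O/\mathfrak m^m$ with $\bigoplus_{j<m}\Sym^j\Lie(G_0)^*\otimes M$, a submodule of $\bigoplus_{j<m}\Sym^j\cH^*\otimes M$. By Lemma \ref{stable} each $J+\mathfrak m^m$ is defined over $F$. By Krull's theorem $J$ is their intersection. So $W$ is defined over $F$.

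The set $\{p:p+W\subset P_0\}$ is therefore closed over $F$. It contains $\tx_0$, hence $P_0$. Thus $W+W\subset W$, and $W$ is a subgroup.
\end{proof}

\begin{defn}
We call $x$ \emph{free} if its image in every non-zero quotient of $A$ is not $F$-rational.
\end{defn}

\begin{prop}\label{free}
If $x$ is free, then $P_0\to A_0$ is a torsor under a vector group $V'\subset V$, and $\tx$ is a generic point of $A\times_{A_0}P_0$ over $F$. In particular $x$ is generic in $A$ over $F$.
\end{prop}
\begin{proof}
By freeness the subgroup of Proposition \ref{torsor} maps onto $A_0$. This gives the first assertion. The sheaves $\cF_m$ on $A_0$ of functions of degree at most $m$ along the fibers of $P_0$ satisfy
\begin{equation}\label{filt}
\cF_m/\cF_{m-1}\cong\Sym^m(V')^*\otimes\O .
\end{equation}
Taking leading terms, we see that a line bundle on $A_0$ has a non-zero section as soon as its pull-back to $P_0$ has one. Also, every regular function on $P_0$ is constant, because its value at the bounded generic point $\tx_0$ lies in $F$.

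We claim that $P_0$ contains no invariant prime divisor $W$. Since $P_0$ is an affine bundle, $\O(W)$ would be the pull-back of a line bundle $\mathcal L$ on $A_0$. This $\mathcal L$ has a non-zero section, so it comes from an ample bundle on a quotient of $A_0$. By Proposition \ref{inv} and \eqref{fmt}, $T_{x_0}(\mathcal L)$ is small. By freeness the quotient is zero. So $W$ is the divisor of a regular function, which is impossible.

Now suppose that $0\ne\chi\in\Xi$. The push-out $A_\chi$ of $A$ by $\chi$ is an extension of $A_0$ by $\bG_m$, given by some $\mathcal L\in\mathrm{Pic}^0(A_0)$. The image of $x$ in $A_\chi$ is $M_0$-rational, so it defines a non-zero rational section $s$ of the pull-back of $\mathcal L$ to $P_0$. Locally $s=u^\chi$, and $\delta s/s$ is regular. Hence every component of the divisor of $s$ is invariant, and by the claim $s$ is regular. So $\mathcal L$ has a non-zero section and is trivial. Then $A_\chi\cong A_0\times\bG_m$, and the image of $x$ in $\bG_m$ is the value of a regular function on $P_0$. It lies in $F$, contrary to freeness.

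Thus $\Xi=0$. By Lemma \ref{monom} the coordinates of $u$ are algebraically independent over $M_0$.
\end{proof}

\begin{cor}\label{reduce}
Let $x$ be an integral point of any semi-abelian variety $A$ over $F$. After finite extensions, there are a semi-abelian subvariety $H$ with split toric part and a point $c\in A(F)$ such that $x-c$ is a free integral point of $H$. The Zariski-closure of $x$ over $F$ is $c+H$. If $A$ is defined over a subfield $K\subset F$, then $H$ is defined over the algebraic closure $K_1$ of $K$ in $F$.
\end{cor}
\begin{proof}
Allowing all finite extensions, choose $H$ of least dimension such that the image of $x$ in $A/H$ is $F$-rational. We may take $H$ connected, as $F$ is algebraically closed in $M$. Extend further so that this image lifts to $c\in A(F)$ and the torus of $H$ splits. Then $x-c$ is free by minimality, and Proposition \ref{free} applies. Finally, $H$ is the closure of its torsion points, so it is defined over $\bar K$ as well as over $F$.
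\end{proof}

\section{Relative second main theorems}\label{rel}
\subsection{Proximity and multiplicities}
We keep the notation of \S\ref{logder}. Call a non-negative function on $\Omega$ \emph{tame} if it is at most a constant plus a small function. If $\lambda_Z(p)$ is tame, then
\begin{equation}\label{tame}
\int_\Omega\lambda_Z(p)\lesssim N_k(p,Z)\quad\text{for some }k .
\end{equation}
The set $R=\{h\in M:\log^+|h|\text{ is tame}\}$ is an $F$-algebra, integrally closed in $M$. By \eqref{der} it contains $h^{(j)}/h$ for all $h\in M^*$ and all $j$.

\begin{lem}\label{abel}
For every closed subscheme $Z\subset G_0$ with $\tx_0\notin Z$, the function $\lambda_Z(\tx_0)$ is tame. Consequently $M_0\subset R$.
\end{lem}
\begin{proof}
The equations $g$ of $Z$ and their derivatives $\delta^jg$ define an invariant subscheme $W\subset Z$, and finitely many of them suffice. Since $(\delta^jg)(\tx_0)\in g(\tx_0)R$, the function $\lambda_Z$ is at most $\lambda_W$ plus a tame function. Now apply Proposition \ref{inv}.

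On each affine chart, an element of $M_0$ is the value of a quotient $h/g$ of regular functions with $g(\tx_0)\neq0$. The second assertion follows by taking for $Z$ the closure of the subscheme $\{g=0\}$.
\end{proof}

We deduce a lemma on logarithmic derivatives in the directions of the fibers.

\begin{lem}\label{partial}
Let $F_1\subset F$ be a field over which $A$ is defined, its torus is split, and $x$ is generic. Let $F_2\subset M$ be a finite extension of $F_1(x)$. Let $\theta$ be an invariant vector field on $A$ over $F_1$, extended to an $F_1$-derivation of $F_2$. Then $\theta h/h\in R$ for all $h\in F_2^*$.
\end{lem}
\begin{proof}
First let $h\in F_1(x)$. We use Borel's Wronskian argument. Choose the toric coordinates over $F_1$. It suffices to treat $h=\sum c_\chi u^\chi$ with $c_\chi\in F_1(x_0)^*$. Then $\theta h$ is a combination of the same monomials with coefficients in $M_0\subset R$. So it is enough to show that $u^\chi/h\in R$ for these $\chi$.

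Group the terms by their classes modulo $\Xi$, to get $h=h_1+\dots+h_m$. Each $h_j$ is non-zero, because $x$ is generic over $F_1$. So it is an $M_0^*$-multiple of each of its monomials. By Lemma \ref{monom} the Wronskian of the $h_j$ is non-zero. Thus $(h_j^{(\nu)}/h_j)_{0\le\nu<m,\,1\le j\le m}$ is an invertible matrix over $M_0$. Solving the equations $h^{(\nu)}=\sum_j(h_j^{(\nu)}/h_j)h_j$, we find $h_j/h\in\sum_\nu M_0\,h^{(\nu)}/h\subset R$, as required.

For the general case, note that $R\cap F_2$ is the intersection of the valuation rings of $F_2$ containing it. Extend one of them to a valuation ring $\mathfrak o$ of an algebraic closure, and extend $\theta$ as well. Call a subfield \emph{good} if $\theta h\in h\mathfrak o$ for all its elements. We have shown that $F_1(x)$ is good, and we must see that its algebraic closure is good. This is known (cf.\ \cite{adh} \S6.3), and the proof is short.

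The valuation ring of the strict henselization of $F_1(x)$ is a union of localizations of \'etale algebras over $\mathfrak o\cap F_1(x)$, so it is stable under $\theta$. Its value group is that of $F_1(x)$. Hence the strict henselization is good. The residue characteristic is $0$, so each of its finite extensions is a tower of extensions of prime degree $p$ by radicals $w=\sqrt[p]{c}$, where the value of $w$ is not in the previous value group. In a sum $\sum_{j<p}c_jw^j$ the non-zero terms have distinct values, and each has logarithmic derivative in $\mathfrak o$. So goodness is preserved at every step.
\end{proof}

\subsection{Truncation to level one}
Let $\bar A=A\times^{\bT}(\P^1)^l$, let $\mathcal L$ be an ample line bundle on it, and write $T_x=T_x(\mathcal L)$.

\begin{prop}\label{gcd}
Let $x$ be free and let $\epsilon>0$.
\begin{enumerate}
\item[\rm(i)] If $Z\subset A$ is closed of codimension at least $2$, then $N_1(x,Z)\lesssim\epsilon T_x$.
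\item[\rm(ii)] If $E\subset A$ is a reduced divisor, then $N_2(x,E)-N_1(x,E)\lesssim\epsilon T_x$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $P=\bar A\times_{A_0}P_0$, $n=\dim A>0$ and $e=\dim V'$. The point $\tx$ is bounded in $P$, and it is generic by Proposition \ref{free}. The derivation $\delta$ acts on $\O_P$, because the functions $\delta u^\chi/u^\chi$ are regular on the charts of $P_0$. We first show that
\begin{equation}\label{codim}
N_1(\tx,W)\lesssim\epsilon T_x\quad\text{for every subvariety $W\subset P$ of codimension at least $2$.}
\end{equation}

The projection $p:P\to\bar A$ is a $V'$-torsor. Filter $p_*\O_P$ by the sheaves $\cF_m$ as in \eqref{filt}. There is an $m_0$ with $\delta\cF_m\subset\cF_{m+m_0}$ for all $m$, as one checks on generators over a finite affine covering. If $q$ is so large that $H^1(\bar A,\mathcal L^q)=0$, then
\begin{equation}\label{count1}
h^0(\mathcal L^q\otimes\cF_m)=h^0(\mathcal L^q)\tbinom{m+e}e .
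\end{equation}

Let $\cG_m$ be the image of $\cF_m$ in $p_*\O_W$. Then $\bigoplus\cG_m/\cG_{m-1}$ is the structure sheaf of a cone $W'\subset\bar A\times V'$. The Rees algebra exhibits $W'$ as a flat degeneration of $W$, so $\dim W'\le n+e-2$. Hence the generic fiber of $W'\to V'$ has dimension at most $n-2$, or is empty. The finitely generated graded $F[V']$-module $H^0(W',\mathcal L^q)$ therefore has rank $\rho(q)=O(q^{n-2})$. Summing its graded pieces, we get for fixed $q$
\begin{equation}\label{count2}
h^0(\mathcal L^q\otimes\cG_m)\le(\rho(q)+o(1))\tbinom{m+e}e\qquad(m\to\infty).
\end{equation}
Fix a large $q$ such that $k=\lceil q/\epsilon\rceil$ satisfies $k\rho(q)<h^0(\mathcal L^q)$.

Let $\cI$ be the ideal of $W$, and let $\cI_j$ be the ideal of those $h$ with $\delta^\nu h\in\cI$ for all $0\le\nu<j$. By Leibniz's rule, $h\mapsto\delta^jh\bmod\cI$ is $\O_P$-linear on $\cI_j$, and its kernel is $\cI_{j+1}$. So the sections of $\mathcal L^q\otimes\cF_m$ which lie locally in $\cI_k$ form a subspace of codimension at most $\sum_{j<k}h^0(\mathcal L^q\otimes\cG_{m+jm_0})$. By \eqref{count1} and \eqref{count2}, this subspace contains a section $s\ne0$ when $m$ is large.

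Since $\tx$ is generic, $s(\tx)\neq0$. Apart from a small set of places, \eqref{delta} shows that $s(\tx)$ vanishes to order at least $k$ wherever $\tx$ meets $W$. Now $s$ is a section of $p^*\mathcal L^q$, whatever the size of $m$, and $\tx$ is bounded. So \eqref{fmt} gives $kN_1(\tx,W)\lesssim qT_x$. This proves \eqref{codim}, and (i) follows by taking the components of the closure of $p^{-1}Z$.

For (ii), let $h$ be a local equation of the closure of $p^{-1}E$. Apart from a small set of places, a multiple intersection of $x$ with $E$ is an intersection of $\tx$ with the closed set $\{h=\delta h=0\}$. Its components of codimension at least $2$ are covered by \eqref{codim}. A component of codimension $1$ is invariant, because $h$ is reduced. Its local equation $g$ then satisfies $\delta g\in(g)$. So $g(\tx)'/g(\tx)$ is regular, and $g(\tx)$ has no zero, outside a small set of places.
\end{proof}

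\subsection{Semi-abelian schemes}
We return to the notation of \S\ref{intr}. For a closed subscheme $Z\subset X$ write $T_f(r;Z)=N(r,f^*Z)+m_f(r,Z)$.

\begin{thm}[Second Main Theorem]\label{smt}
Assume that $X^\circ_K=A$ is a semi-abelian variety and that $X_K$ is an equivariant compactification of it. Let $Z\subset X$ be a closed subscheme such that $Z_{\bar K}$ contains no orbit of $A_{\bar K}$, and let $\epsilon>0$. Then there are a Zariski-closed $\Sigma\subsetneq X$ and constants $k,C$ such that every holomorphic $f:Y\to X$ with $f(Y)\not\subset\Sigma$ satisfies the following, up to $C\cE_f(r)+O(\ell(r))\,\|$:
\begin{enumerate}
\item[\rm(i)] $T_f(r;Z)\le N_k(r,f^*Z)$;
\item[\rm(ii)] $T_f(r;Z)\le N_1(r,f^*Z)+\epsilon T_f(r)$, if $Z_K\cap A$ is a reduced divisor;
\item[\rm(iii)] $T_f(r;Z)\le\epsilon T_f(r)$, if $Z_K\cap A$ has codimension at least $2$.
\end{enumerate}
\end{thm}
\begin{proof}
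We argue as in \S\ref{generic}; for (i) we let $k$ grow with $C$ in the index set. It suffices to prove the inequalities for $x$, with $\lesssim$. After finite extensions the torus of $A$ splits and Corollary \ref{reduce} applies. The point $x$ is generic in $A$ over $K_1$.

The equations $g$ of $Z_K$ and all their derivatives $\theta_1\cdots\theta_jg$ by invariant vector fields define an $A$-stable closed subset of $Z_K$. By hypothesis it is empty. So on each affine chart finitely many of them generate the unit ideal. By Lemma \ref{partial} their values at $x$ lie in $g(x)R$. Hence $\lambda_Z(x)$ is tame, and \eqref{tame} gives (i).

The coset $c+H$ is the fiber of $A\to A/H$ over a point generic over $K_1$. So $Z$ cuts out on it a reduced divisor in case (ii), and a set of codimension at least $2$ in case (iii); either may be empty. We apply Proposition \ref{gcd} to $x-c\in H$. Its order function is $\lesssim C'T_x(L)$, with $C'$ independent of $\epsilon$. Then (ii) and (iii) follow from (i), since $N_k\le N_1+k(N_2-N_1)$ and $N_k\le kN_1$.
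\end{proof}

\subsection{Proof of the Main Theorem}
We prove \eqref{goal}. Apply Corollary \ref{reduce} to $a(x)$, to obtain $H$, $c$ and $K_1$.

\emph{Step 1: reduction to a dominant map.} Choose a birational morphism $\hat X\to X_{K_1}$, with $\hat X$ smooth and projective, having two properties. The reduced preimage $\hat D$ of $D\cup\del X$ is a simple normal crossing divisor, and the map to $A/H$ extends to a morphism from $\hat X$ to a projective compactification of $A/H$. Logarithmic forms pull back to logarithmic forms, and $N_1(x,\del X)$ is small. Therefore
\[
T_x(K_X+D)\lesssim T_x(K_{\hat X}+\hat D),\qquad N_1(x,\hat D)\lesssim N_1(x,D).
\]
The image of $x$ in $A/H$ is $F$-rational, and it is generic over $K_1$ in the image of $\hat X$. Let $X'$ be the component containing $x$ of the fiber over this point. It is smooth and projective over $F$, the divisor $D'=\hat D|_{X'}$ has simple normal crossings, and $K_{X'}=K_{\hat X}|_{X'}$.

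Let $\del X'\subset D'$ be the preimage of $\del X$. The morphism $a'=a-c:X'\setminus\del X'\to H$ is quasi-finite at $x$, and $a'(x)$ is generic in $H$ over $F$. So $a'$ is dominant and generically finite, and $x$ is generic in $X'$ over $F$. If $H=0$, then $x$ is $F$-rational and \eqref{goal} is trivial. Let $n=\dim H>0$.

\emph{Step 2: the logarithmic ramification divisor.} Let $\theta_1,\dots,\theta_n$ be a basis of the invariant vector fields of $H$. The dual volume form pulls back to a non-zero section of $K_{X'}+D'$; let $\Gamma\ge0$ be its divisor. Locally $K_{X'}+D'$ is generated by a form $\bigwedge_jdz_j/z_j$ with rational functions $z_j$. There $\Gamma$ has the equation $1/\det(\theta_\nu z_j/z_j)$. By Lemma \ref{partial}, with $F_1=F$ and $F_2=F(X')$, the determinant lies in $R$. So $\lambda_\Gamma(x)$ is tame, and for some $k$
\begin{equation}\label{step2}
T_x(K_{X'}+D')\lesssim N_k(x,\Gamma).
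\end{equation}

\emph{Step 3: truncation.} Let $E\subset H$ be a reduced divisor containing the image of $\Gamma\setminus\del X'$. Let $Z\subset H$ be the closure of the images of the components contracted by $a'$; it has codimension at least $2$. Consider a component of $\Gamma\setminus\del X'$ which is not contracted, and let $e$ be its ramification index. Its multiplicity in $a'^*E$ is $e$. Its multiplicity in $\Gamma$ is $e$ if it lies in $D'$, and $e-1$ otherwise.

Now consider a place, outside a small set, where $x$ meets $\Gamma$, while $a'(x)$ avoids $Z$ and meets $E$ with multiplicity one. Then $x$ meets $\Gamma$ with multiplicity one, at a component with $e=1$. Such a component lies in $D'$. Hence
\[
N_k(x,\Gamma)\lesssim N_1(x,D')+kN_1(a'(x),Z)+k\bigl(N_2(a'(x),E)-N_1(a'(x),E)\bigr).
\]
By Proposition \ref{gcd}, applied with a sufficiently small constant in place of $\epsilon$, the sum of the last two terms is $\lesssim\epsilon T_x(L)$. With \eqref{step2} and Step 1 this proves \eqref{goal}, and Theorem \ref{main}. \qed

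\section{About Problems \ref{p1}, \ref{p2} and \ref{p3}}\label{sections}
In this section $B$ is a smooth affine curve and $K=\C(B)$, or $B$ is a punctured disk and $K$ is the field of germs of meromorphic functions at its center. In the second case everything is understood near the center. Let $A$ be a semi-abelian variety over $K$, with a model $\sA\to B$. Nothing is assumed about the reduction at the punctures.

We allow a holomorphic section $f$ of $\sA$ to have finitely many poles, so that the notion depends only on $A$. We call $f$ \emph{rational} if $f\in A(K)$; this is equivalent to $\liminf T_f(r)/\log r<\infty$. Let $X(f)\subset A$ be the Zariski-closure of $f$ over $K$. It is geometrically irreducible, since $K$ is algebraically closed in the field of meromorphic functions on $B$. We call $f$ \emph{non-degenerate} if $X(f)=A$.

The previous results apply with $Y=B$. For an affine curve we take a finite morphism $\xi:B\to\C$. For a disk with coordinate $t$ we take a multiple of $1/t$. In this case the data are defined over a finitely generated field $\C(S)\subset K$, and the induced map $B\to S$ extends over the center. In both cases $\cE_f(r)=\log^+T_f(r)+O(\log r)$.

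\subsection{On Problem \ref{p1}}
Let $D\neq0$ be a reduced divisor on $A$. After a finite base change, there is a smooth projective equivariant compactification of $A$ in which the closure $\bar D$ contains no orbit. If the stabilizer of $D$ is finite, then $\bar D$ is big (see \cite{nwy2} \S3 or \cite{nw} \S5.6 for both facts). Let $\sD$ and $\bar\sD$ be the closures in models over $B$. A non-degenerate section is transcendental, so Theorem \ref{smt} gives:

\begin{thm}\label{smtsec}
There is an integer $k$ such that, for every non-degenerate holomorphic section $f$ and every $\epsilon>0$,
\begin{align*}
T_f(r;\bar\sD)&\le N_k(r,f^*\sD)+O(\log^+T_f(r)+\log r)\ \|,\\
T_f(r;\bar\sD)&\le N_1(r,f^*\sD)+\epsilon T_f(r)\ \| .
\end{align*}
\end{thm}

\subsection{On Problem \ref{p2}}
\begin{thm}[Bloch--Ochiai]\label{bo}
For every holomorphic section $f$ there is a semi-abelian subvariety $H\subset A$ such that the image of $f$ in $A/H$ is rational and $X(f)$ is the fiber over it. Thus, after a finite base change, $X(f)$ is a translate of $H$ by a rational section.
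\end{thm}
\begin{proof}
Divide $A$ by the identity component of the stabilizer of $X(f)$. We may then assume that the stabilizer is finite, and we must show that $f$ is rational.

Take $I$ to be a point and $\cE=\log^+T_f+\log r$. The varieties $A$ and $X(f)$ are defined over a field $K_0\subset K\cap F$, after shrinking the disk in the local case. Corollary \ref{reduce} gives a subgroup $H$, defined over an algebraic extension $K_1$ of $K_0$, with $f+H\subset X(f)$. The set $\{p\in X(f):p+H\subset X(f)\}$ is closed over $K_1$ and contains the generic point $f$. So $H$ stabilizes $X(f)$, and $H=0$. This means that $T_f(r)=O(\log^+T_f(r)+\log r)\,\|$. Hence $f$ is rational.
\end{proof}

\begin{rmk}
If $A$ is abelian and $f$ is strictly transcendental in the sense of \cite{cnz} \S6.2, then by that definition the rational quotient section is a constant section of the trace. So the results of \cite{cnz} \S6 hold with arbitrary reduction. The example in \S6.1 there agrees with Theorem \ref{bo}: its closure is a translate by a non-constant rational section.
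\end{rmk}

\subsection{On Problem \ref{p3}}
Part (i) below is the relative form of a theorem of Corvaja--Noguchi \cite{cn}.

\begin{thm}[Big Picard]\label{bp}
Let $f$ be a holomorphic section and $D\ne0$ a reduced divisor on $A$.
\begin{enumerate}
\item[\rm(i)] Assume that $f$ is non-degenerate and that $D$ is irreducible with finite stabilizer. Then $f(B)\cap\sD$ is Zariski-dense in $\sD$. That is, for every closed $Z\subsetneq D$, the section meets $\sD$ infinitely often outside the closure of $Z$.
\item[\rm(ii)] In general, $f$ meets $\sD$ only finitely often if and only if $X(f)\cap D=\emptyset$. If $A$ is abelian and $D$ is big, this forces $f$ to be rational.
\end{enumerate}
\end{thm}
\begin{proof}
(i) Suppose that the assertion fails for $Z$. The closure $\bar Z\subset\bar D$ contains no orbit, and $Z$ has codimension at least $2$ in $A$. Theorem \ref{smtsec} and Theorem \ref{smt}(iii) give $T_f(r;\bar\sD)\le\epsilon T_f(r)\,\|$ for every $\epsilon>0$. Since $\bar D$ is big, $T_f(r)\le CT_f(r;\bar\sD)+O(\log r)$. So $f$ is rational, a contradiction.

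(ii) If $X(f)$ and $D$ are disjoint, their closures meet in finitely many fibers only. The case $X(f)\subset D$ is clear. In the remaining case, by Theorem \ref{bo}, a base change and a translation, we may assume that $X(f)=H$ is a subgroup. Take a component of the divisor $D\cap H$, divide $H$ by the identity component of its stabilizer, and apply (i). This gives infinitely many intersections. Finally, a big divisor on an abelian variety is ample, so it meets every subvariety of positive dimension.
\end{proof}

\begin{rmk}
In full generality both questions of Problem \ref{p3} have negative answers. Take $B=\C$ and $A=\bG_m^2$. The transcendental section $(e^z,-e^z)$ omits the big divisor $u_1+u_2=1$. The non-degenerate section $(e^{2\pi iz},e^{2\pi iz^2})$ meets the big divisor $(u_1-1)(u_2-1)=0$ only where $u_2=1$.
\end{rmk}

\section{Heights}\label{heights}
We use again the notation of \S\ref{intr}. For a morphism $f:\bar Y\to X$ from a smooth projective curve of genus $g$, with image not in $\del X$, put
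\[
e(f)=\deg(\pi\circ f)^*L_S+\#f^{-1}(\del X)+g+1 .
\]

\begin{thm}\label{alg}
Under the hypotheses of Theorem \ref{main}, there are a Zariski-closed $\Sigma\subsetneq X$ and a constant $C$ such that
\[
\deg f^*(K_X+D)\le\#f^{-1}(D)+\epsilon\deg f^*L+C\,e(f)
\]
for all $\bar Y$ and all $f$ with image not in $\Sigma$. In cases {\rm(ii)} and {\rm(iii)} of Theorem \ref{smt} one has in the same way, respectively,
\[
\deg f^*Z\le\#f^{-1}(Z)+\epsilon\deg f^*L+C\,e(f),\qquad \deg f^*Z\le\epsilon\deg f^*L+C\,e(f).
\]
\end{thm}
\begin{proof}
Choose a non-constant $\xi:\bar Y\to\P^1$ of degree $d\le g+1$, and put $Y=\xi^{-1}(\C)$. Multiply the inequalities of Theorems \ref{main} and \ref{smt} by $d/\log r$ and let $r\to\infty$ outside the exceptional set. Order functions tend to degrees, and the limits of the functions $N_1$ are at most the corresponding cardinalities. The limit for $N_\xi$ is at most $2g-2+2d$, and that for $\log r$ is $d$.
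\end{proof}

This contains the geometric Lang--Vojta conjecture for our families, together with its analytic counterpart.

\begin{cor}
In Theorem \ref{main}, let $\del X=D$ and assume that $K_X+D$ is big on $X_K$. Then there are $\Sigma\subsetneq X$ and $C$ such that $\deg f^*L\le C\,e(f)$ for all algebraic curves not in $\Sigma$. If $S$ is a curve and $B\subset S$ is a smooth affine open subset, then the holomorphic sections $B\to X\setminus D$ not contained in $\Sigma$ are rational and of bounded height.
\end{cor}
\begin{proof}
For large $m$ the divisor $K_X+D+m\pi^*L_S$ is big. By Kodaira's lemma, a multiple of it is the sum of $L$ and an effective divisor, which we add to $\Sigma$. Now take $\epsilon$ small in Theorems \ref{alg} and \ref{main}. For a holomorphic section the latter gives $T_f(r)=O(\log r)\,\|$, so the section is rational, and the former bounds its height.
\end{proof}

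\section{Problems and remarks}
{\bf (a)} For transcendental sections the constant $C$ is immaterial. For general curves our inequalities are weaker than the conjectures of Griffiths and Vojta, because $C$ is not specified and depends on $\epsilon$. The hypothesis of Theorem \ref{main} holds trivially when $S=X$. So removing $T_{\pi\circ f}$ from \eqref{err} would prove Griffiths' conjecture for every projective manifold.

\smallskip
\noindent{\bf (b)} The coefficient of $2g-2$ in Theorem \ref{alg} cannot in general be close to $1$. In the $n$-th power of a compact Shimura curve, the curves \'etale over all the factors are Zariski-dense and have $\deg f^*K_X=n(2g-2)$; cf.\ \cite{acg}.

\smallskip
\noindent{\bf (c)} The ultraproduct makes the proof ineffective.

\begin{quest}
Can $C$ and the degree of $\Sigma$ be bounded explicitly? Can $C$ be taken independent of $\epsilon$?
\end{quest}

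\end{document}
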